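\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corr}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{{\normalfont(\roman{enumi})}}

\makeatletter
\renewcommand{\subsection}{\@startsection{subsection}{2}{0pt}{-3ex
plus -1ex minus -0.2ex}{-2mm}{\normalfont\bfseries}}
\makeatother

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\calo}{{\mathcal O}}
\newcommand{\T}{{\mathcal T}}
\newcommand{\U}{{\mathcal U}}
\newcommand{\K}{{\mathcal K}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
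\newcommand{\ratto}{\dashrightarrow}
\newcommand{\Nef}{\operatorname{Nef}}
\newcommand{\Amp}{\operatorname{Amp}}
\newcommand{\Bg}{\operatorname{Big}}

\title{Symplectic varieties: walls\\ and termination of flips}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $X$ be a complex symplectic variety with arbitrary singularities,
projective over an arbitrary quasiprojective base, and let $\Delta$ be
an effective $\R$-Cartier divisor on $X$. We prove that every minimal
model program for $(X,\Delta)$ terminates, and that the number of
steps has a bound independent of the choices made. This settles the
termination part of the log-flip conjecture for symplectic varieties
in all dimensions. The proof rests on a structure theorem: the ample
cones of the $\Q$-factorial terminal models of $X$, together with
their translates by a Coxeter group, are the chambers of a hyperplane
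arrangement in an open convex cone. When $X$ is itself such a model
and $\Delta$ is movable, we also prove that all maximal sequences of
$\Delta$-flops have the same length and end with the same variety.
\end{abstract}

\tableofcontents

\section*{Introduction}

The log-flip conjecture has two parts: flips exist, and every sequence
of flips is finite \cite[\S 5-1]{KMM}. D. Kaledin \cite{K1} studied
the first part for holomorphically symplectic manifolds. He proved
that their birational contractions are semismall, introduced twistor
deformations, and used them to show that a flop is again smooth and
symplectic, provided that a certain algebra is finitely generated.
Existence of flips is now a general theorem \cite{BCHM}. Twistor
deformations have grown into Y. Namikawa's theory of Poisson
deformations, which gives the smoothness of flops unconditionally
\cite{N2}. The present paper deals with the second part. We prove the
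following.
\begin{itemize}
\item Let $X$ be a symplectic variety, projective over a
quasiprojective variety $S$, and let $\Delta$ be an effective
$\R$-Cartier divisor on $X$. Then there is a number $N$ such that
every minimal model program for $(X,\Delta)$ over $S$ has at most $N$
steps.
\end{itemize}
There is no assumption on the singularities, on the dimension, or on
the map $X \to S$. In particular, $X$ may be compact, and it may be
the total space of a Lagrangian fibration over a non-compact base.

For general pairs, termination of arbitrary sequences of flips is
open. Among the recent results are termination for fourfolds with
rational boundary \cite{O2}, and K. Hashizume's theorem for klt pairs
with big boundary \cite{Ha}. In the symplectic case, termination was
proved for projective irreducible symplectic manifolds by
D. Matsushita and D.-Q. Zhang \cite{MZ} and by C. Lehn and G. Pacienza
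\cite{LP}. It was extended to primitive symplectic varieties with
terminal hyperquotient singularities by C. Lehn, G. Mongardi and
G. Pacienza \cite{LMP1}, and to Enriques manifolds in \cite{DROTX}.
These proofs go through V. Shokurov's criterion \cite{Sh}. The
criterion needs semicontinuity and the ascending chain condition for
minimal log discrepancies, and this is where the restrictions on the
singularities come from. It gives no bound on the number of steps.

We do not use minimal log discrepancies. Instead, we describe how the
ample cones of all the models of $X$ fit together. Two cases of this
description are known. For resolutions of a conical symplectic
singularity, Namikawa \cite{N3}, \cite{N4} showed that the ample cones
and their translates by a Weyl group are cut out by hyperplanes (see
also \cite{BPW}). For compact hyperk\"ahler manifolds there is a
similar picture, due to D. Huybrechts \cite{Hu}, E. Markman \cite{Ma},
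and E. Amerik and M. Verbitsky \cite{AV}; for singular primitive
varieties see \cite{LMP2}. It relies on the period map and on the
Beauville--Bogomolov form, and neither is available over a general
base. We show that Namikawa's local theorem, combined with convexity,
gives the picture over any base. Weyl groups appeared earlier in the
birational geometry of threefolds, see \cite{Mat}.

Termination then has a short proof. A flop crosses one hyperplane, and
the divisor $\Delta$ dictates the direction of the crossing. There may
be infinitely many hyperplanes which $\Delta$ allows one to cross. But
by reflecting in the fixed components of $\Delta$, we show that all
but finitely many of them can only be reached by first crossing some
other hyperplane in the forbidden direction.

We rely on two recent theorems. One is Kaledin's conjecture \cite{K2}
that symplectic singularities are conical, proved by C. Xu and
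Z. Zhuang \cite{XZ}. The other is the existence of minimal models
\cite{O1}, \cite{HJL}. The latter is only needed to know that {\em
one} minimal model exists; the statement that the existence of one
minimal model bounds all programs (Theorem~\ref{cond}) does not depend
on it. Our method says nothing about Calabi--Yau varieties in the
strict sense, whose chambers need not be cut out by hyperplanes. Nor
does it cover varieties which are birational, but not crepant
birational, to symplectic ones.

Section~\ref{prem} contains the precise statements and a plan of the
paper.

\section{Statements of the results.}\label{prem}

\subsection*{Notations.} Varieties are irreducible and quasiprojective
over $\C$. We fix a base variety $S$. Unless another base is named,
all maps are over $S$, and the words ``nef'', ``ample'' and ``big''
are relative to $S$. A birational map is {\em small} if it is an
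isomorphism in codimension one. A {\em birational contraction} is a
birational map between normal varieties projective over $S$ whose
inverse contracts no divisors. The spaces $N^1$ have real
coefficients.

\begin{defn}[\cite{Be}]
A {\em symplectic variety} is a normal variety $Y$ with a closed
non-degenerate $2$-form on its smooth locus which extends to a regular
form on a resolution of $Y$. A {\em terminalization} of $Y$ is a
crepant projective birational morphism $X \to Y$ with $X$
$\Q$-factorial and terminal.
\end{defn}

A symplectic variety has trivial canonical bundle and canonical, hence
rational, singularities. Terminalizations exist \cite[Corollary
1.4.3]{BCHM} and are symplectic. If $Y \ratto Y'$ is a birational
contraction and $Y$ is symplectic, then $Y'$ is symplectic and the map
is crepant. Indeed, the form is non-degenerate on $Y'$ in codimension
one, and it is regular on a common resolution.

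We allow the steps of a program to be as general as possible.

\begin{defn}\label{step}
Let $X$ be a normal variety projective over $S$, and let $D$ be an
$\R$-Cartier divisor on $X$. A {\em $D$-step} is a diagram
$$
X \overset{f}{\longrightarrow} Z \overset{f'}{\longleftarrow} X'
$$
of birational morphisms of normal varieties projective over $S$, such
that $f$ is not an isomorphism, $-D$ is $f$-ample, $f'$ is small
(possibly an isomorphism), and the pushforward $D'$ of $D$ to $X'$ is
$\R$-Cartier and $f'$-ample. A {\em $D$-program} is a sequence
$X = X_0 \ratto X_1 \ratto \cdots$ in which $X_i \ratto X_{i+1}$ is a
$D_i$-step, $D_i$ being the pushforward of $D$.

A {\em minimal model} of $D$ is a birational contraction
$X \ratto Y^+$ such that the pushforward $D^+$ is $\R$-Cartier and
nef, and the pullback of $D$ to a common resolution is greater than or
equal to the pullback of $D^+$.
\end{defn}

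If $X$ is symplectic, then $K_X$ is trivial, and a minimal model
program for a pair $(X,\Delta)$ is a $\Delta$-program. Here is our
main result.

\begin{theorem}\label{main}
Let $X$ be a symplectic variety projective over $S$, and let $\Delta$
be an effective $\R$-Cartier divisor on $X$. Then the lengths of all
$\Delta$-programs are bounded. In particular, there is no infinite
sequence of $(K_X+\Delta)$-flips over $S$.
\end{theorem}

What we prove directly is the following.

\begin{theorem}\label{cond}
Let $X$ be a symplectic variety projective over $S$, and let $D$ be an
$\R$-Cartier divisor on $X$ which has a minimal model. Then the
lengths of all $D$-programs are bounded.
\end{theorem}

To deduce Theorem~\ref{main}, choose $\varepsilon > 0$ such that
$(X,\varepsilon\Delta)$ is klt. By the theorem of Z. Hu, Y. Ji and
K. Liu \cite{HJL}, which builds on \cite{O1}, a log canonical pair
with $\R$-boundary, projective over a quasiprojective variety, has a
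good minimal model as soon as its log canonical divisor is relatively
pseudoeffective. A minimal model of the klt pair
$(X,\varepsilon\Delta)$ is a minimal model of $\Delta$ in our sense.

\begin{corr}\label{cover}
The conclusion of Theorem~\ref{main} also holds in the following two
cases.
\begin{enumerate}
\item $X$ is normal, projective over $S$, and is the image of a
symplectic variety under a finite morphism.
\item $S$ is a point, $X$ is a projective klt variety with
$K_X \equiv 0$, and its Beauville--Bogomolov decomposition has no
irreducible Calabi--Yau factor of dimension $\geq 3$.
\end{enumerate}
\end{corr}

To state the structure theorem, assume that the symplectic variety $X$
is $\Q$-factorial and terminal. A {\em model} of $X$ is a normal
$\Q$-factorial variety $X'$ projective over $S$, together with a small
birational map $X \ratto X'$. Models are terminal and symplectic. We
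use strict transform to identify the divisors on all the models, and
to identify all the spaces $N^1(X'/S)$ with
$$
V = N^1(X/S).
$$
Let $\Bg \subset V$ be the open cone of big classes, and let
$$
M = \Bg \cap \bigcup_{X'} \Nef(X')
$$
be the cone of big movable classes. A {\em contraction} is a
birational morphism $X' \to Y$ from a model to a normal variety
projective over $S$. It is a terminalization of $Y$, and every other
terminalization of $Y$ is also a model. A prime divisor $E$ on $X$ is
{\em contractible} if it is exceptional for some contraction.

In Section~\ref{geom} we attach to each contractible divisor $E$ a
linear form $\ell_E$ on $V$ with $\ell_E(E) = -2$. This gives a
reflection
\begin{equation}\label{refl}
s_E(x) = x + \ell_E(x)E, \qquad x \in V.
\end{equation}

\begin{theorem}\label{walls}
Let $X$ be a $\Q$-factorial terminal symplectic variety projective
over $S$.
\begin{enumerate}
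\item The reflections $s_E$ generate a Coxeter group $W$. The set
$\T = W \cdot M$ is an open convex cone in $V$, and $M$ meets every
$W$-orbit in $\T$ in exactly one point.
\item There is a $W$-invariant set of rational hyperplanes in $V$,
locally finite in $\T$, whose chambers in $\T$ are exactly the cones
$w\Amp(X')$, where $w \in W$ and $X'$ is a model. Distinct pairs
$(w,X')$ give distinct chambers.
\end{enumerate}
\end{theorem}

We call these hyperplanes {\em walls}. Section~\ref{def} recalls what
we need about conical singularities. Theorem~\ref{walls} is proved in
Section~\ref{arr}, and Theorem~\ref{cond} and Corollary~\ref{cover}
are proved in Section~\ref{term}.

The last Section~\ref{app} contains an application. By a {\em flop} we
mean a diagram $X_1 \to Z \leftarrow X_2$ of small contractions of two
distinct models, each of relative Picard number one. It is a
{\em $D$-flop} if $D$ is negative on the curves contracted in $X_1$.

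\begin{theorem}\label{unique}
Let $X$ be as in Theorem~\ref{walls}, and let $D$ be an effective
$\R$-divisor whose class lies in the closure of $M$. Then all maximal
sequences of $D$-flops starting from $X$ have the same length, flop
the same rays of curve classes up to order, and end with the same
model. The divisor $D$ is nef on this model.
\end{theorem}

\section{Geometry.}\label{geom}

In this section $X$ is a $\Q$-factorial terminal symplectic variety
projective over $S$.

\subsection{Models and cones.} The first three parts of the next
statement are standard. They follow from the base point free theorem
and from the existence and finiteness of minimal models
\cite[Theorem 1.2, Corollary 1.1.5]{BCHM}, applied to klt pairs
$(X,\varepsilon D)$ with $D$ effective and big. The decomposition in
(iii) is Nakayama's $\sigma$-decomposition \cite[Chapter III]{Nak}.

\begin{prop}\label{std}\mbox{}
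\begin{enumerate}
\item The cones $\Amp(X')$ are pairwise disjoint. Inside $\Bg$, the
cones $\Nef(X')$ are locally rational polyhedral and form a locally
finite family.
\item A class $x \in \Nef(X') \cap \Bg$ is the pullback of an ample
class under a contraction $X' \to Y_x$. The variety $Y_x$ depends only
on $x$, and the models on which $x$ is nef are the terminalizations of
$Y_x$.
\item Every $x \in \Bg$ is uniquely a sum $P(x) + N(x)$, where
$P(x) \in M$ and $N(x)$ is an effective divisor exceptional over
$Y_{P(x)}$. The map $P$ is continuous.
\item Let $x \in M$, and let $p:V \to N^1(X'/Y_x)$ be the projection.
For every small enough neighborhood $B$ of $x$, the only models whose
nef cones meet $B$ are the terminalizations $X'$ of $Y_x$, and for them
$$
\Nef(X') \cap B = p^{-1}\big(\Nef(X'/Y_x)\big) \cap B.
$$
For $x' \in B \cap M$, the map $Y_{x'} \ratto Y_x$ is a morphism.
\end{enumerate}
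\end{prop}

\begin{proof}[Proof of (iv)]
The first claim follows from (i) and (ii). By (i), near $x$ the cone
$\Nef(X')$ coincides with its tangent cone at $x$. The interior of the
tangent cone consists of the classes $z$ such that $z + cx$ is ample
for $c \gg 0$, and these are the classes ample over $Y_x$. This gives
the equality. It shows that if $x' \in B$ is nef on $X'$, then so is
$x' - \varepsilon x$ for small $\varepsilon$. Hence every curve
contracted by $X' \to Y_{x'}$ is contracted by $X' \to Y_x$.
\end{proof}

If $X \to S$ is birational, then every class is big. In this case
there are finitely many models, and their nef cones are rational
polyhedral.

\subsection{Exceptional divisors.}\label{exc} Let $g:X' \to Y$ be a
contraction, and let $E$ be a $g$-exceptional prime divisor. Then
$g(E)$ has codimension two in $Y$. For smooth $X'$ this is a case of
Kaledin's semismallness theorem \cite{K1}, and in general it is proved
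in \cite{N1}. Near a general point of $g(E)$, the variety $Y$ is
analytically the product of a Du Val singularity and a smooth germ,
and $g$ is induced by the minimal resolution. In particular, all
terminalizations of $Y$ agree there.

The exceptional curves in a transversal surface form a Dynkin diagram,
and monodromy acts on this diagram. The exceptional divisors with
image $g(E)$ correspond to the orbits of monodromy. Let $\Gamma$ be a
curve in the orbit which corresponds to $E$. We call it a {\em general
curve} of $E$. The general curves sweep out a dense subset of $E$, lie
in the smooth locus of $X'$, and are numerically equivalent to each
other. An orbit consists either of disjoint curves, or of the two
middle curves of a diagram $A_{2k}$. Accordingly, $E \cdot \Gamma$ is
$-2$ or $-1$. We set
$$
\ell^g_E(x) = -2\,\frac{x \cdot \Gamma}{E \cdot \Gamma},
\qquad x \in V.
$$

\begin{lemma}\label{cartan}\mbox{}
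\begin{enumerate}
\item The form $\ell^g_E$ takes integer values on Weil divisors, and
$\ell^g_E(E) = -2$. It is non-negative on $M$ and on every prime
divisor other than $E$.
\item As $E$ and $E'$ run over the $g$-exceptional prime divisors, the
numbers $-\ell^g_E(E')$ form a Cartan matrix of finite type.
\end{enumerate}
\end{lemma}

\begin{proof}
The form $\ell^g_E$ is the degree on $\Gamma$ or on $2\Gamma$. A class
ample on some model is represented by an effective $\R$-divisor which
does not contain $E$, and such a divisor does not contain a general
$\Gamma$. This proves (i). If $g(E) \neq g(E')$, then
$\ell^g_E(E') = 0$. If $g(E) = g(E')$, then $-\ell^g_E(E')$ equals
$2(e \cdot e')/(e \cdot e)$, where $e$ and $e'$ are the traces of $E$
and $E'$ on a transversal surface. The intersection form on this
surface is negative definite, and (ii) follows.
\end{proof}

\begin{lemma}\label{indep}
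The form $\ell^g_E$ does not depend on the contraction $g$.
\end{lemma}

\begin{proof}
Every contraction has the form $X' \to Y_x$ with $x \in M$. Let $J(x)$
be the set of its exceptional prime divisors, and for $E \in J(x)$
write $\ell_{E,x}$ for the corresponding form. Suppose that $E$ lies
in $J(x_0)$ and in $J(x_1)$. Put
$$
z_t = (1-t)x_0 + tx_1 + cE, \qquad t \in [0,1],
$$
where $c$ is so large that $\ell_{E,x_0}(z_t) < 0$ for all $t$. The
classes $z_t$ are big. By Lemma~\ref{cartan}~(i), $E$ is a component
of $N(z_t)$, so that $E \in J(P(z_t))$. The uniqueness in
Proposition~\ref{std}~(iii) gives $P(z_0) = x_0$ and $P(z_1) = x_1$.
Thus $x_t = P(z_t)$ is a continuous path from $x_0$ to $x_1$ along
which $E$ stays contracted.

For $t'$ close to $t$ there is a morphism $Y_{x_{t'}} \to Y_{x_t}$.
The images of $E$ in both varieties have codimension two, so the
morphism between these images is generically finite. Hence a general
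curve of $E$ over $Y_{x_{t'}}$ is also a general curve of $E$ over
$Y_{x_t}$. Therefore $\ell_{E,x_t}$ is locally constant in $t$.
\end{proof}

From now on we write $\ell_E$ for this form, and we keep the notation
$J(x)$. We call a class $x \in V$ {\em dominant} if $\ell_E(x) \geq 0$
for all contractible $E$.

\begin{lemma}\label{dom}\mbox{}
\begin{enumerate}
\item The cone $M$ is the set of big dominant classes.
\item If $x \in M$ and $E$ is contractible, then $\ell_E(x) = 0$ if
and only if $E \in J(x)$.
\item If $E$, $E'$ are contractible and $\ell_E(E') = 0$, then
$\ell_{E'}(E) = 0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Classes in $M$ are dominant by Lemma~\ref{cartan}~(i). Suppose
that $x$ is big and $N(x) \neq 0$. The forms $\ell_E$ with
$E \in J(P(x))$ vanish on $P(x)$. By Lemma~\ref{cartan}~(ii), one of
them is negative on $N(x)$. So $x$ is not dominant.

(ii) Clearly $\ell_E(x) = 0$ for $E \in J(x)$. Conversely, let
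$\ell_E(x) = 0$. Then $\ell_E(x + \varepsilon E) < 0$ for
$\varepsilon > 0$, so $E$ is exceptional over
$Y_{P(x + \varepsilon E)}$. For small $\varepsilon$ this variety maps
to $Y_x$.

(iii) Take a big class $h$, and put $z = h + bE + cE'$ with
$c \gg b \gg 0$. Both $\ell_E(z)$ and $\ell_{E'}(z)$ are negative.
Hence $E$ and $E'$ both lie in $J(P(z))$, and
Lemma~\ref{cartan}~(ii) applies.
\end{proof}

\section{Conical singularities.}\label{def}

A {\em conical} symplectic variety is an affine symplectic variety $C$
with a $\C^*$-action which contracts it to a point $0 \in C$, and for
which the symplectic form has positive weight. We quote two theorems.

\begin{theorem}[{\cite[Theorem 1.2]{XZ}}]\label{xz}
Let $y$ be a point of a symplectic variety $Y$. Then there is a
conical symplectic variety $C$ such that the completions of $Y$ at $y$
and of $C$ at $0$ are isomorphic.
\end{theorem}

By Artin approximation \cite[Corollary 2.6]{Ar}, the pointed varieties
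$(Y,y)$ and $(C,0)$ then have a common \'etale neighborhood. We will
not need any compatibility between the symplectic forms.

Fix a terminalization $\wt{C} \to C$, and put $U = N^1(\wt{C}/C)$.
The $\C^*$-action lifts to every terminalization \cite[Proposition
A.7]{N2}, and under this action every contracted curve degenerates to
a cycle in the central fiber. So a class in $U$ is determined by its
restriction to the central fiber, and nefness can be checked there.

Namikawa identifies $U \otimes \C = H^2(\wt{C},\C)$, by means of the
period map, with the base of the universal Poisson deformation of
$\wt{C}$. The base of the universal Poisson deformation of $C$ is the
quotient of this space by a finite group $W_C$ which acts linearly on
$U$.

\begin{theorem}[{\cite[Main Theorem and Remark 10]{N4}}]\label{nam}
There is a finite $W_C$-invariant set $\HH_C$ of rational hyperplanes
in $U$ whose chambers are the cones $w\Amp(C'/C)$, where $w \in W_C$
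and $C'$ is a terminalization of $C$.
\end{theorem}

We need two complements. The first one is surely known to experts.

\begin{lemma}\label{weyl}
For every exceptional prime divisor $F$ of $\wt{C} \to C$, the
reflection $s_F$ of $U$ defined by \eqref{refl} lies in $W_C$.
\end{lemma}

\begin{proof}
By \cite[Theorem 1.1]{N3} and its proof (see also \cite[\S 2.2]{BPW}
and \cite[Remark 10]{N4}), $W_C$ is the product of the Weyl groups of
the folded Dynkin diagrams of Subsection~\ref{exc}, and the
restriction of classes to the transversal surfaces is equivariant. A
folded Weyl group is generated by the orthogonal reflections in the
sums of curves over the orbits of monodromy. So there is an element
$w \in W_C$ such that, for every $x \in U$, all the forms $\ell_{F'}$
vanish on $wx - s_Fx$. By Lemma~\ref{cartan}~(ii), it remains to show
that $wx - x$ is a linear combination of exceptional divisors.

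The smooth locus $C^{reg}$ is open both in $C$ and in $\wt{C}$. So the
universal Poisson deformation of $\wt{C}$ induces a formal deformation
of $C^{reg}$, and this deformation is pulled back from the quotient of
the base by $W_C$. Its period map is the restriction map
$U \otimes \C \to H^2(C^{reg},\C)$. Therefore this map is
$W_C$-invariant. Its kernel is spanned by the exceptional divisors.
\end{proof}

For a morphism $T \to C$ and a variety $Z$ over $C$, we write
$Z_T = Z \times_C T$, and we use the same notation for divisors.

\begin{lemma}\label{cl}
Let $(T,t) \to (C,0)$ be an \'etale neighborhood, and let $L$ be a
Weil divisor on $\wt{C}_T$. After we replace $T$ by a Zariski
neighborhood of $t$, the divisor $L$ becomes linearly equivalent to
the pullback of a Weil divisor on $\wt{C}$.
\end{lemma}

\begin{proof}
Let $\wh{C} \to \wt{C}$ be a $\C^*$-equivariant projective resolution,
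and let $\Phi$ be the reduced fiber of $\wh{C}$ over $0$. Taking
strict transforms and direct images, we see that it suffices to prove
the claim for a line bundle $L$ on $\wh{C}_T$.

The action extends to a morphism $m:C \times \A^1 \to C$. Let
$\U \to C \times \A^1$ be the pullback of $T \to C$ under $m$, and let
$\wh{\U}$ be its further pullback to $\wh{C} \times \A^1$. The scheme
$\wh{\U}$ is smooth. Over $\A^1 \setminus \{0\}$, the action on
$\wh{C}$ gives a morphism from $\wh{\U}$ to $\wh{C}_T$. Pull $L$ back
by this morphism, and extend the result to a line bundle
$\mathcal L$ on $\wh{\U}$.

The map $m$ sends $\{0\} \times \A^1$ and $C \times \{0\}$ to the
point $0$. Hence the point $t$ defines a lifting of
$(\Phi \times \A^1) \cup (\wh{C} \times \{0\})$ to $\wh{\U}$. Let
$L_0$ be the restriction of $\mathcal L$ to $\wh{C} \times \{0\}$. The
restriction of $\mathcal L$ to $\Phi \times \A^1$ is a family of line
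bundles which contains both $L|_\Phi$ and $L_0|_\Phi$. So the bundle
$L_1 = L \otimes (L_0)_T^{-1}$ has trivial Chern class in
$H^2(\Phi,\Z)$.

Let $\tau:\wh{C}_T \to T$ be the projection. Since $T$ has rational
singularities, $R^1\tau_*\calo = 0$. By the exponential sequence,
$L_1$ is trivial over an analytic neighborhood of $t$. Therefore the
algebraic sheaf $\tau_*L_1$ is invertible at $t$, and the map
$\tau^*\tau_*L_1 \to L_1$ is an isomorphism along $\Phi$. Thus $L_1$
is trivial over a Zariski neighborhood of $t$.
\end{proof}

\section{Walls.}\label{arr}

\subsection{The birational case.} We first prove Theorem~\ref{walls}
when $X$ is a terminalization of the base. By
Lemma~\ref{cartan}~(ii), in this case the $s_E$ generate a finite
reflection group $W$. By Lemma~\ref{dom}~(i), its fundamental chamber
is the union of the finitely many nef cones.

\begin{prop}\label{birat}
Let $X \to Y$ be a terminalization of a symplectic variety, and let
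$V = N^1(X/Y)$. Then the complement in $V$ to the union of the cones
$w\Amp(X'/Y)$ is a finite union of rational hyperplanes.
\end{prop}

\begin{proof}
Fix a point $y \in Y$. Choose a conical variety $C$ as in
Theorem~\ref{xz}, and a connected common \'etale neighborhood $(T,t)$
of $(Y,y)$ and $(C,0)$. We will shrink $T$ around $t$ when needed. If
$X'$ and $C'$ are terminalizations of $Y$ and of $C$, then $X'_T$ and
$C'_T$ are terminal and crepant over $T$. Hence they are isomorphic in
codimension one. Over a general point of any subvariety of codimension
two in $T$, they are both given by the minimal resolution.

\smallskip\noindent{\em Step 1: the comparison map.} Let $L$ be a Weil
divisor on $X$. By Lemma~\ref{cl}, the strict transform of $L_T$ on
$\wt{C}_T$ is linearly equivalent to the pullback of a divisor on
$\wt{C}$. The class of this divisor in $U$ is determined by its
restriction to the central fiber, so it depends only on $L$. Denote it
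by $r(L)$, and extend $r$ to $\R$-divisors by linearity.

Shrink $T$ so that $t$ lies in the image of every exceptional prime
divisor of $\wt{C}_T \to T$. We claim that for every exceptional prime
divisor $F$ of $\wt{C} \to C$, the divisor $F_T$ is irreducible. It is
not empty, since the image of $F$ is $\C^*$-invariant and so contains
$0$. Let $F'$ be one of its components. By Lemma~\ref{cl}, $F'$ has
the same degree on the general curves of all the components of $F_T$.
But this degree is negative for the component $F'$, and it would be
non-negative for any other component.

It follows that the exceptional divisors of $\wt{C}$ are partitioned
into sets $I(E)$, possibly empty, indexed by the exceptional divisors
$E$ of $X$, so that $E_T$ is the strict transform of
$\sum_{F \in I(E)} F_T$. For $F \in I(E)$, the general curves of $F_T$
are general curves of $E$. Thus we have
\begin{equation}\label{comp}
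r(E) = \sum_{F \in I(E)} F, \qquad
\ell_F(r(L)) = c_F\,\ell_E(L) \quad\text{for } F \in I(E),
\end{equation}
with some constants $c_F > 0$.

\smallskip\noindent{\em Step 2: nef cones.} Let $X'$ be a
terminalization of $Y$, and let $A$ be a divisor on $X'$ ample over
$Y$. By \eqref{comp}, the class $r(A)$ is dominant. By
Lemma~\ref{dom}~(i), it is nef on some terminalization $C'$ of $C$,
and therefore semiample over $C$. So the strict transform of $A_T$ on
$C'_T$ is semiample over $T$. It has the same algebra of sections as
$A_T$, and $A_T$ is ample over $T$. Hence the small map
$C'_T \ratto X'_T$ is a morphism $g$.

Since $g$ is small, the strict transform of any $L_T$ is $g^*L_T$.
Moreover, $g$ maps the central fiber of $C'$ onto the fiber $X'_y$. We
conclude that $r$ descends to a linear map $r:V \to U$, and that
\begin{equation}\label{nefy}
x \in V \text{ is nef on } X'_y \iff r(x) \in \Nef(C'/C).
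\end{equation}

\smallskip\noindent{\em Step 3: reflections.} Let $E$ be an
exceptional prime divisor of $X$. Let $w$ be the longest element of
the Weyl group generated by the $s_F$ with $F \in I(E)$. By
Lemma~\ref{weyl}, we have $w \in W_C$. If $\ell_E(x) = 0$, then $w$
fixes $r(x)$ by \eqref{comp}. On the other hand, the classes
$F \in I(E)$ form a base of a root system, so $-w$ permutes them.
Hence $w(r(E)) = -r(E)$. Since $V = \ker\ell_E \oplus \R E$, we obtain
\begin{equation}\label{equiv}
r \circ s_E = w \circ r.
\end{equation}

\smallskip\noindent{\em Step 4: conclusion.} Let $\HH_y$ be the set of
those preimages $r^{-1}(H)$, $H \in \HH_C$, which are different from
$V$. Let $\HH$ be the union of the sets $\HH_y$ over all $y \in Y$. It
is $W$-invariant by \eqref{equiv}.

By \eqref{nefy} and Theorem~\ref{nam}, every cone $\Nef(X'/Y)$ lies on
one side of each hyperplane in $\HH$. It is also an intersection of
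half-spaces bounded by such hyperplanes, because a class is nef over
$Y$ exactly when it is nef on every fiber. By invariance, both
statements hold for the cones $w\Nef(X'/Y)$. These finitely many
rational polyhedral cones cover $V$. So every hyperplane in $\HH$ lies
in the union of their boundaries, and hence is spanned by one of their
facets. Thus $\HH$ is finite, and its union is the union of the
boundaries.
\end{proof}

\subsection{The Coxeter group.} We return to an arbitrary base $S$. By
Lemma~\ref{cartan}~(i) and Lemma~\ref{dom}~(iii), the numbers
$-\ell_E(E')$ form a generalized Cartan matrix, indexed by the
possibly infinite set of contractible divisors. Let $W$ be its Weyl
group. It is a Coxeter group. The formula \eqref{refl} defines an
action of $W$ on $V$: if two generators satisfy a braid relation, then
$V$ is the direct sum of the plane spanned by $E$, $E'$ and of
$\ker\ell_E \cap \ker\ell_{E'}$, and the relation holds on both
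summands.

The divisors $E$ need not be linearly independent in $V$; the
components of a singular fiber of an elliptic surface are an example.
So we take roots and coroots in the free lattices with bases
$\alpha_E$ and $\alpha_E^\vee$. We map these lattices equivariantly to
$V$ and to $V^*$ by $\alpha_E \mapsto -E$ and
$\alpha_E^\vee \mapsto \ell_E$. Let $l$ be the length function on $W$.
Recall that $w\alpha_E$ and $w\alpha^\vee_E$ are positive if
$l(ws_E) > l(w)$ and negative otherwise, and that $s_E$ permutes the
positive real coroots other than $\alpha_E^\vee$ \cite[\S 3.7,
\S 3.11]{Kac}. The usual properties of the dominant chamber
\cite[\S 3.12]{Kac} remain true in our setting.

\begin{lemma}\label{kac}\mbox{}
\begin{enumerate}
\item If $x$ is dominant, then $wx - x$ is a non-negative combination
of contractible divisors.
\item If $x$ and $wx$ are dominant, then $w$ is a product of
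reflections $s_E$ with $\ell_E(x) = 0$.
\item A class $z$ has a dominant $W$-translate if and only if the
number $n(z)$ of positive real coroots negative on $z$ is finite.
\end{enumerate}
\end{lemma}

\begin{proof}
If $l(ws_E) > l(w)$, then $ws_Ex = wx + \ell_E(x)\,wE$, and $wE$ is a
non-negative combination of contractible divisors. This gives (i) by
induction. In (ii), choose $E$ with $l(ws_E) < l(w)$. Then
$\ell_E(x) = (w\alpha^\vee_E)(wx) \leq 0$, so $\ell_E(x) = 0$, and we
may replace $w$ by $ws_E$. For (iii), note that $n(wx) \leq l(w)$ for
dominant $x$, and that $n(s_Ez) = n(z) - 1$ if $\ell_E(z) < 0$.
\end{proof}

\subsection{Proof of Theorem~\ref{walls}.} By Lemma~\ref{dom}~(ii),
all the forms $\ell_E$ are strictly positive on a class ample on some
model. Thus Lemma~\ref{kac}~(ii) and Proposition~\ref{std}~(i) show
that the cones $w\Amp(X')$ are pairwise disjoint for distinct pairs
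$(w,X')$. In particular, $W$ acts faithfully. Lemma~\ref{kac}~(ii)
also shows that $M$ meets each orbit at most once.

Let us prove that $\T$ is convex. Take $z = w_1x_1 + w_2x_2$ with
$x_1,x_2 \in M$. Then $n(z) \leq n(w_1x_1) + n(w_2x_2)$ is finite, so
some translate $wz$ is dominant. By Lemma~\ref{kac}~(i), $wz$ is the
sum of $x_1 + x_2$ and an effective class. Hence it is big, and
$wz \in M$ by Lemma~\ref{dom}~(i).

Next we describe $\T$ near a point $x \in M$. Let $W_x$ be the finite
group generated by the $s_E$ with $E \in J(x)$; it fixes $x$. Choose a
small $W_x$-invariant open neighborhood $B$ of $x$, as in
Proposition~\ref{std}~(iv). The projection $p:V \to N^1(X'/Y_x)$ is
surjective and $W_x$-equivariant. The $W_x$-translates of the cones
$\Nef(X'/Y_x)$ cover its target. So $B$ is covered by the cones
$w\Nef(X')$, where $w \in W_x$ and $X'$ is a terminalization of $Y_x$.
In particular, $B \subset \T$, and $\T$ is open. By disjointness, no
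other cone $w\Amp(X')$ meets $B$.

Let $\Sigma$ be the complement in $\T$ to the union of all the cones
$w\Amp(X')$. Applying Proposition~\ref{birat} to $Y_x$ and translating
by $W$, we obtain the following.
\begin{itemize}
\item Near each point of $\T$, the set $\Sigma$ is a finite union of
rational hyperplanes.
\end{itemize}
Now let $H$ be any hyperplane in $V$. Consider the points of
$H \cap \T$ which have a neighborhood in $H$ contained in $\Sigma$.
They form an open subset of $H \cap \T$. This subset is also closed:
if a finite union of hyperplanes contains a non-empty open piece of
$H$, then $H$ is one of these hyperplanes. Since $H \cap \T$ is
convex, the subset is either empty or the whole of $H \cap \T$. Call
$H$ a wall in the second case, provided that $H$ meets $\T$.

By the local description, the walls are rational and locally finite in
$\T$, and their union in $\T$ is $\Sigma$. The set of walls is
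$W$-invariant. Its chambers are the connected components of
$\T \setminus \Sigma$, that is, the cones $w\Amp(X')$. \qed

\section{The main theorem.}\label{term}

\subsection{Sequences of flops.} We keep the assumptions of
Theorem~\ref{walls}. Let $X_1 \to Z \leftarrow X_2$ be a flop, and let
$\ell \in V^*$ be the class of a curve contracted in $X_1$. We call
$\ell$ the {\em class of the flop}; it is defined up to a positive
factor. The ample cone of $Z$ is open in the hyperplane $\ker\ell$,
and it lies in both nef cones. Hence $\ker\ell$ is a wall, and it is
the only wall which separates $\Amp(X_1)$ from $\Amp(X_2)$. The form
$\ell$ is positive on the first chamber and negative on the second
one. We say that the flop {\em crosses} this wall.

Fix a contraction $X^+ \to Y^+$, and let $J$ be the set of its
exceptional prime divisors. Let $P \in V$ be the pullback of a nef
class on $Y^+$, not necessarily big. Put
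$$
\Pi = P + \sum_{E \in J} \R_{\geq 0}E \subset V.
$$
The group $W_J$ generated by the $s_E$ with $E \in J$ is finite, and
it fixes $P$. Choose classes $h \in \Amp(X)$ and $h^+ \in \Amp(X^+)$.
The convex hull of the finite set $W_Jh \cup \{h^+\}$ is a compact
subset of $\T$. Therefore the set $\K$ of walls which meet it is
finite.

\begin{prop}\label{key}
Let $X = X_0 \ratto X_1 \ratto \cdots$ be a sequence of flops, with
classes $\ell_0,\ell_1,\dots$. Assume that each $\ell_i$ is negative
at some point of $\Pi$. Then all the walls crossed by this sequence
belong to $\K$.
\end{prop}

\begin{proof}
Let $H$ be one of these walls, and let $X_i \ratto X_{i+1}$ be the
first flop which crosses it. Put $\ell = \ell_i$. Then $\ell(h) > 0$.

Suppose first that $\ell(P) < 0$. The class $P$ lies in the closure of
the chamber $\Amp(X^+)$, so $\ell(h^+) < 0$. Thus $H$ meets the
segment $[h,h^+]$.

Suppose now that $\ell(P) \geq 0$. By assumption, $\ell(E_0) < 0$ for
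some $E_0 \in J$. Let $x$ be the pullback of an ample class from the
base of the flop $X_i \ratto X_{i+1}$. Then $\ell(x) = 0$. Since the
contraction is small, Lemma~\ref{dom}~(ii) gives $\ell_E(x) > 0$ for
all $E \in J$. Choose $w \in W_J$ for which $\ell(wx)$ is minimal, and
put $\ell' = \ell \circ w$. The kernel of $\ell'$ is the wall
$w^{-1}H$. We have
$$
\ell'(x) \leq \ell(s_{E_0}x) = \ell_{E_0}(x)\,\ell(E_0) < 0.
$$
Since $x$ is nef on $X_i$, the form $\ell'$ is negative on the chamber
$\Amp(X_i)$. By minimality we also have, for every $E \in J$,
$$
0 \leq \ell'(s_Ex) - \ell'(x) = \ell_E(x)\,\ell'(E),
$$
so that $\ell'(E) \geq 0$. Moreover, $\ell'(P) = \ell(P) \geq 0$. Thus
$\ell'$ is non-negative on $\Pi$, and it cannot be the class of a flop
in our sequence. In other words, the sign of $\ell'$ on the chambers
$\Amp(X_j)$ never changes from positive to negative as $j$ increases.
This sign is negative for $j = i$, so it is negative for $j = 0$.

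We conclude that $\ell(wh) < 0 < \ell(h)$. Hence $H$ meets the segment
$[h,wh]$.
\end{proof}

\subsection{Proof of Theorem~\ref{cond}.} Now $X$ is an arbitrary
symplectic variety projective over $S$, and $X \ratto Y^+$ is a
minimal model of $D$. Fix a terminalization $\wt{X} \to X$. We apply
the above theory to $\wt{X}$, and we put $V = N^1(\wt{X}/S)$ and
$\rho = \dim V$. The terminalizations of any birational contraction of
$X$ are models of $\wt{X}$. Let $X^+$ be a terminalization of $Y^+$,
and let $P$ be the class of the pullback of $D^+$. These data, with
$h \in \Amp(\wt{X})$, define $J$, $\Pi$ and $\K$ as above. We will
show that every $D$-program has at most
\begin{equation}\label{bound}
(\rho+1)|\K| + \rho
\end{equation}
steps.

Consider a $D$-program with steps $X_i \to Z_i \leftarrow X_{i+1}$.
Let $\delta_i \in V$ be the class of the pullback of $D_i$ to a
terminalization of $X_i$. It does not depend on the terminalization.

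\smallskip\noindent{\em Step 1: $\delta_i \in \Pi$.} Take a common
resolution of $\wt{X}$, $Y^+$ and $X_0,\dots,X_i$, with maps $q$ to
$Y^+$ and $p_j$ to $X_j$. Write
$$
p_0^*D = p_i^*D_i + G_i = q^*D^+ + G.
$$
The divisor $G$ is effective and $q$-exceptional. The divisor $G_i$ is
$p_i$-exceptional, and it is effective by the negativity lemma
\cite[Lemma 3.39]{KM}, applied to each step. The divisor
$G_i - G = q^*D^+ - p_i^*D_i$ is $p_i$-nef, and
$p_{i*}(G - G_i) = p_{i*}G$ is effective. By the negativity lemma
again, $0 \leq G - G_i \leq G$. So $p_i^*D_i - q^*D^+$ is effective
and $q$-exceptional. Pushing it forward to $\wt{X}$, we get the claim.

\smallskip\noindent{\em Step 2: lifting to flops.} We construct
terminalizations $\wt{X}_i \to X_i$ by induction, starting with
$\wt{X}_0 = \wt{X}$. The class $\delta_{i+1}$ is nef over $Z_i$ on a
terminalization of $X_{i+1}$. So $\ell_E(\delta_{i+1}) \geq 0$ for
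every $E$ exceptional over $Z_i$. Starting from $\wt{X}_i$, run a
minimal model program with scaling for $\delta_{i+1}$ over $Z_i$. It
terminates by \cite[Corollary 1.4.2]{BCHM}, since every class is big
over $Z_i$. It contracts no divisors, because the extremal ray of a
contraction of $E$ is spanned by $\ell_E$. Thus it is a sequence of
$\delta_{i+1}$-flops, and it ends with a model $\wt{X}_{i+1}$ on which
$\delta_{i+1}$ is nef over $Z_i$. Since $D_{i+1}$ is ample over $Z_i$,
Proposition~\ref{std}~(ii), applied over the base $Z_i$, shows that
$\wt{X}_{i+1}$ is a terminalization of $X_{i+1}$.

Together these flops form one sequence starting from $\wt{X}$. By
Step~1 and Proposition~\ref{key}, it only crosses walls from $\K$.

\smallskip\noindent{\em Step 3: counting.} Let $J_i$ be the set of
prime divisors of $\wt{X}$ exceptional over $X_i$. These sets
increase. By Lemma~\ref{cartan}~(ii), each of them is linearly
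independent in $V$. Hence at most $\rho$ steps of the program are not
small.

Let $X_i \ratto X_{i+1}$ be a small step. Then $J_{i+1} = J_i$, and
$\delta_i - \delta_{i+1}$ is a linear combination of the divisors
$E \in J_i$. By Lemma~\ref{indep}, the forms $\ell_E$ with $E \in J_i$
vanish both on $\delta_i$ and on $\delta_{i+1}$. Their Cartan matrix
is invertible, so $\delta_{i+1} = \delta_i$. This class is not nef
over $Z_i$ on $\wt{X}_i$. Therefore the step lifts to at least one
flop.

Thus a run of consecutive small steps lifts to a sequence of
$\delta$-flops for one fixed class $\delta$, with at least one flop
for each step. A $\delta$-flop crosses its wall towards the side which
contains $\delta$, so no wall is crossed twice. Hence the run has at
most $|\K|$ steps. There are at most $\rho+1$ maximal runs, and we
obtain \eqref{bound}. \qed

\subsection{Proof of Corollary~\ref{cover}.} (i) Let $X' \to X$ be
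finite and surjective, with $X'$ symplectic, and let $\Delta'$ be the
pullback of $\Delta$. Given a $\Delta$-program on $X$, take the
normalizations of all the varieties $X_i$ and $Z_i$ in the function
field of $X'$. Relative ampleness and smallness are preserved, and a
morphism which contracts a curve still does so. We obtain a
$\Delta'$-program of the same length, and Theorem~\ref{main} applies.

(ii) By the decomposition theorem \cite{HP}, $X$ has a finite cover
which is the product of an abelian variety and of symplectic
varieties. Multiplying $X$ and the whole program by an elliptic curve
if necessary, we may assume that the abelian factor has even
dimension. Then the cover is symplectic, and (i) applies. \qed

\section{An application -- uniqueness of the outcome.}\label{app}

\begin{proof}[Proof of Theorem~\ref{unique}]
As explained after Theorem~\ref{cond}, the divisor $D$ has a minimal
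model $Y^+$. Let $X^+$ be a terminalization of $Y^+$. The class of $D$
is $P + N$, where $P$ is pulled back from a nef class on $Y^+$, and
$N$ is effective and exceptional over $Y^+$. Since $D$ is dominant,
Lemma~\ref{cartan}~(ii) gives $N = 0$. Thus $D$ is nef on $X^+$.

Choose for each wall $H$ an equation $\ell_H$ which is positive on
$\Amp(X)$, and let
$$
\K_D = \{H \mid \ell_H(D) < 0\}.
$$
Every wall in $\K_D$ separates $\Amp(X)$ from $\Amp(X^+)$, so $\K_D$
is finite. A $D$-flop crosses its wall towards the side which contains
$D$. Hence a sequence of $D$-flops starting from $X$ crosses only
walls from $\K_D$, and it crosses each of them at most once.

Let $X'$ be the last model of a maximal sequence. We claim that $D$ is
nef on $X'$. If it is not, join $D$ to a general class in $\Amp(X')$.
The interior of this segment consists of big classes on which all the
forms $\ell_E$ are positive. The segment leaves $\Nef(X')$ through an
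interior point $x$ of a facet. By Lemma~\ref{dom}~(ii), the
contraction $X' \to Y_x$ is small. It has relative Picard number one,
and $D$ is negative on its curves. So it has a $D$-flop, which
contradicts maximality.

Since $D$ is nef on $X'$, the form $\ell_H$ is negative on $\Amp(X')$
for every $H \in \K_D$. So the sequence crosses exactly the walls from
$\K_D$, each of them once. Its length is $|\K_D|$, and the classes of
its flops are the forms $\ell_H$ with $H \in \K_D$. Finally, the
chamber $\Amp(X')$ is determined by the set of walls which separate it
from $\Amp(X)$.
\end{proof}

\begin{remark}
If $D$ is ample on a model $X^+$, then $\K_D$ is the set of all walls
separating $X$ from $X^+$. Any chain of flops between these two models
has to cross all of them. So every maximal sequence of $D$-flops is a
shortest chain of flops from $X$ to $X^+$.
\end{remark}

\begin{remark}
The outcome need not be unique when $D$ is not movable. Let $X$ be a
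four-dimensional quiver variety with dimension vector $(1,1,1)$, for a
triangle with one doubled edge. Over its affinization, $V$ is a plane
and there are three walls. One of them is the mirror of the unique
exceptional divisor $E$, and $s_E$ exchanges the other two. The
half-plane $M$ consists of three chambers, and $-E$ lies inside the
middle one. Starting from this chamber, an $E$-program may flop to
either side before it contracts $E$. The two choices give different
minimal models.
\end{remark}

\end{document}
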